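\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Star}{\operatorname{St}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\eps{\epsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Th{\Theta}

\begin{document}

\begin{abstract}
We prove that the multicommodity flow-cut gap of an undirected network with
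vertex capacities is bounded in terms of its treewidth, for arbitrary demands.
The same holds for polymatroid capacities. To our knowledge, the best previous
bound grew with the number of terminals even for series-parallel graphs.

The proof constructs a random real valued function on the graph which separates
points in expectation, and whose expected oscillation on each star is at most a
constant times the radius of the star. It is built by composing monotone maps of
the line with mean equal to the identity, extending the diffusion used by Cheeger
and Kleiner to embed spaces of Lipschitz dimension one in $L_1$.
\end{abstract}

\title[Diffusion of cuts and polymatroid networks]{Diffusion of monotone cuts, and
flows in polymatroid networks of bounded treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\tableofcontents}

\section{Introduction}

\subsection*{Overview}
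For networks with edge capacities, approximate max-flow/min-cut theorems are
equivalent to bilipschitz embedding theorems with target $L_1$ \cite{gnrs}. When
the capacities sit on the vertices, an embedding in $L_1$ no longer suffices
\cite{fhl}, and constant bounds are known in few cases. In this paper we obtain a
constant bound for every class of graphs of bounded treewidth. The main tool comes
from the work of Cheeger and Kleiner \cite{ck} on inverse limits of metric graphs.

\subsection*{Vertex capacities}
Let $G=(X,E)$ be a finite connected graph, and suppose that each unordered pair of
distinct vertices has a {\bf demand} $\dem(x,y)\geq 0$. A {\bf routing} of the
demands is an assignment of nonnegative weights to paths, such that the paths
joining $x$ to $y$ have total weight $\dem(x,y)$. The simplest case of our result
is the following.

\begin{theorem}
\label{thm-vertex}
For every $k$ there is a $C_k<\infty$ with the following property. Suppose $G$ has
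treewidth less than $k$, and let $c:X\to[0,\infty)$. Assume that for every
$W\subset X$, the pairs which cannot be joined by a path in $G\setminus W$ have
total demand at most $\sum_{v\in W}c(v)$. Then $\dem/C_k$ has a routing in which
the paths containing any vertex $v$ have total weight at most $c(v)$.
\end{theorem}

\subsection*{Polymatroid capacities}
Edge and vertex capacities have a common generalization, whose multicommodity
theory was developed by Chekuri, Kannan, Raja and Viswanath \cite{ckrv}. Let $E(v)$
be the set of edges at $v$.

\begin{definition}
A {\bf polymatroid network} on $G$ is a family of monotone submodular functions
$\rho_v:2^{E(v)}\to[0,\infty)$, $v\in X$, with $\rho_v(\emptyset)=0$. The {\bf load}
of an edge in a routing is the total weight of the paths using it. A routing is
{\bf feasible} if for all $v$ and all $S\subset E(v)$, the loads of the edges in $S$
add up to at most $\rho_v(S)$.

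For $S\subset E$, let $\capa(S)$ be the minimum of $\sum_v\rho_v(\pi^{-1}(v))$ over
all maps $\pi:S\to X$ which send each edge to one of its endpoints. Let $\dem(S)$ be
the total demand of the pairs disconnected by deleting $S$. The {\bf cut condition}
holds if $\dem(S)\leq\capa(S)$ for all $S\subset E$.
\end{definition}

The cut condition is necessary for a feasible routing to exist. The factor by which
it fails to be sufficient is the {\bf flow-cut gap}. Our main result bounds this
factor.

\begin{theorem}
\label{thm-main}
For every $k$ there is a $C_k<\infty$ such that, whenever a polymatroid network on a
graph of treewidth less than $k$ satisfies the cut condition, the demands $\dem/C_k$
have a feasible routing.
\end{theorem}

Graphs which exclude a fixed planar minor have bounded treewidth \cite{rs}. Hence:

\begin{corollary}
The polymatroid flow-cut gap is bounded on every minor-closed family which does not
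contain all planar graphs.
\end{corollary}

\subsection*{Relation with earlier work}
Gupta, Newman, Rabinovich and Sinclair \cite{gnrs} conjectured that for edge
capacities the gap is bounded on every proper minor-closed family, and they proved
this for series-parallel graphs. Two recent preprints of OpenAI establish the planar
and bounded treewidth cases \cite{oaiplanar,oaitw}.

Much less was known about the same question for vertex and polymatroid capacities.
With $n$ terminals, the gap is $O(\log n)$ in all graphs \cite{fhl,ckrv}. For
series-parallel graphs, the embeddings of Brinkman, Karagiozova and Lee \cite{bkl}
give $O(\sqrt{\log n})$. Constant bounds were known in minor-free graphs when the
demands have product form \cite{fhl,ckrv}. For arbitrary demands, Lee, Mendel and
Moharrami \cite{lmm} proved a constant bound for planar graphs whose terminals lie on
one face, and in particular for outerplanar graphs. Krauthgamer, Lee and Rika
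\cite{klr} extended this to a bounded number of faces.

As far as we know, Theorem \ref{thm-vertex} is new already for treewidth two. Taking
the $\rho_v$ additive in Theorem \ref{thm-main}, one recovers the theorem of
\cite{oaitw}. We do not use \cite{oaiplanar,oaitw}. We know these preprints only from
their abstracts, and so cannot exclude some overlap in method. Our argument does not
treat general planar graphs, and we make no attempt to optimize $C_k$.

\subsection*{Random maps to the line}
Give the edges of $G$ positive lengths, and let $d$ be the path metric on $X$. For
$w\in X$ and $r>0$, the {\bf star} $\Star(w,r)$ consists of $w$ and those neighbors
$x$ of $w$ with $d(w,x)\leq r$. By duality, Theorem \ref{thm-main} follows from:

\begin{theorem}
\label{thm-line}
For every $k$ there is a $K=K(k)$ such that if $G$ has treewidth less than $k$, then
for any edge lengths there is a random function $F:X\to\R$ with:
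\begin{enumerate}
\item $\E|F(x)-F(y)|\geq d(x,y)$ for all $x,y\in X$.
\item $\E\diam F(\Star(w,r))\leq Kr$ for all $w\in X$, $r>0$.
\end{enumerate}
\end{theorem}

Two examples show how (2) differs from the more familiar Lipschitz conditions.

\begin{example}
Let $G$ consist of a vertex $w$ joined to $n$ leaves by edges of length $1$. Let
$F=n$ at one random leaf, and $F=0$ elsewhere. This is an isometric embedding in
$L_1$, but $\diam F(\Star(w,1))=n$. Condition (2) forces the short edges at a vertex
to be stretched on essentially the same event.
\end{example}

\begin{example}
If $F$ satisfies (1) and is almost surely $K$-Lipschitz, then it embeds $X$ in $L_2$
with distortion at most $K$. The diamond graphs are series-parallel and have
unbounded Euclidean distortion \cite{nr}. So the samples of $F$ in Theorem
\ref{thm-line} cannot be uniformly Lipschitz.
\end{example}

\subsection*{Discussion of the proof of Theorem \ref{thm-line}}
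Cheeger and Kleiner start from a Lipschitz function $u:X\to\R$, and diffuse its
sublevel sets. The boundary of each set moves independently on different branches of
the space, while the measure of the boundaries crossing any given edge is conserved
\cite[Sections 6, 7]{ck}. Because of this conservation law, the process can be
iterated indefinitely at no cost. In terms of functions, a step replaces $u$ on one
branch by $\psi\circ u$, where $\psi$ is a random nondecreasing map with
$\E\psi(y)=y$ which fixes the values of $u$ at the places where the branch is
attached.

The diffusion separates points provided that $u$ is Lipschitz light. Here no such
function is given, so we must keep changing $u$ as we descend a tree decomposition.
To do this, we carry a bounded number of Lipschitz functions at once. Several of them
must order the current bag in the same way. On the bag, these are reparametrizations
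of their average by monotone maps whose mean is the identity. Thus replacing them by
their average is again a diffusion step which conserves length. Once several functions
coincide, they can be perturbed in opposite directions. A convexity lemma shows that
the Lipschitz constants stay bounded, however often this is repeated.

The difficulty in (2) is that a vertex $w$ may lie in arbitrarily many bags, and each
averaging may stretch the line near the value at $w$. We therefore arrange the
averaging steps in boundedly many levels, with rapidly decreasing amplitudes. A
perturbation at one level moves the value at $w$ away from the other values on the
bag. This lets the later steps, at deeper levels, act near it by translations.

Some of the ingredients are standard. Random choices which are conditionally
independent along a tree decomposition are used in \cite{ckr}. Our levels are in the
spirit of the splits of trees in \cite{colcombet}, and our random Lipschitz functions
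are a variant of those of Rao \cite{rao}. The passage from control on stars to
polymatroid cuts follows the approach of \cite{ckrv,lmm}.

\subsection*{Organization of the paper}
Section \ref{sec-prelim} fixes notation and proves two elementary lemmas. The levels
are defined in Section \ref{sec-levels}, the families of Lipschitz functions in
Section \ref{sec-families}, and the diffusion in Section \ref{sec-diffusion}. Section
\ref{sec-stars} contains the upper bound in Theorem \ref{thm-line}, and Section
\ref{sec-lower} contains the lower bound. Theorems \ref{thm-vertex} and
\ref{thm-main} are deduced in Section \ref{sec-flows}.

\section{Notation and preliminaries}
\label{sec-prelim}

Until Section \ref{sec-flows}, we fix $G$, $d$ and $k$ as in Theorem \ref{thm-line}.
Constants depend only on $k$.

\subsection{Tree decompositions}
There is a finite rooted tree with a nonempty {\bf bag} $B_t\subset X$ of at most $k$
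vertices at each node $t$, such that every edge of $G$ lies in a bag, and the nodes
whose bags contain a given vertex $w$ form a nonempty subtree $T_w$. The node of
$T_w$ nearest the root is the {\bf top} of $w$. After inserting nodes, we may assume
that the bag at the root $o$ is a single vertex, and that every other bag has at most
one vertex which is not in the bag of its parent.

We then subdivide each edge of the tree once, and give the new node the same bag as
its parent. The new nodes are called {\bf copies}. Note that a copy has exactly one
child, and is not the top of any vertex.

We write $t^-$ for the parent of $t$, and $s\preceq t$ if $s$ is an ancestor of $t$
or $s=t$. Paths in the tree are denoted $[s,t]$, $(s,t]$, and so on. Let
$$
X_t=\bigcup_{r\succeq t}B_r\,,\qquad
h_t(x)=\dist\big(x,\,B_t\cup(X\setminus X_t)\big)\,.
$$
Every path in $G$ from $X_t$ to $X\setminus X_t$ meets $B_t$. Therefore
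$h_t=\dist(\cdot,B_t)$ on $X_t$. If $s\preceq t$, then $h_t\leq h_s$, and
\begin{equation}
\label{eqn-through}
h_s(x)=\min_{a\in B_t}\big(h_s(a)+d(a,x)\big)\qquad\text{for }x\in X_t\,.
\end{equation}

\subsection{Averaging in the permutohedron}
Let $[n]=\{1,\ldots,n\}$, and let $\Pi_n$ be the set of $z\in\R^n$ such that
$$
\sum_{i=1}^n z_i=0\,,\qquad
\sum_{i\in I}z_i\leq\frac{|I|(n-|I|)}{n}\quad\text{for all }I\subset[n]\,.
$$
Every $z\in\Pi_n$ satisfies $|z_i|\leq 1$ for all $i$.

\begin{lemma}
\label{lem-average}
Let $z\in\Pi_n$ and $\emptyset\neq J\subset[n]$. Let $\bar z$ be obtained from $z$ by
replacing the coordinates in $J$ with their average. If $w\in\R^n$ is supported on
$J$, $\sum_iw_i=0$, and $|w_i|\leq\frac1n$ for all $i$, then $\bar z+w\in\Pi_n$.
\end{lemma}
\begin{proof}
Put $Q(x)=x(n-x)/n$. Given $I$, let $q=|J|$, $r=|I\cap J|$ and $b=|I\setminus J|$.
The constraints on $z$ for $I\setminus J$ and $I\cup J$ give
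$$
\sum_{i\in I}\bar z_i\leq\Big(1-\frac rq\Big)Q(b)+\frac rq\,Q(b+q)
=Q(b+r)-\frac{r(q-r)}{n}\,.
$$
On the other hand, $\sum_{i\in I}w_i\leq\min(r,q-r)/n\leq r(q-r)/n$.
\end{proof}

\subsection{Random Lipschitz functions}
Since $G$ has no $K_{k+1}$ minor, the padded decomposition theorem \cite{kpr,aggnt}
applies. It says that for every $\Delta>0$ there is a random partition of $X$ into
sets of diameter at most $\Delta$, such that for all $x\in X$ and $\de>0$, the ball
$B(x,\de\Delta)$ meets more than one of the sets with probability at most $C(k)\de$.

\begin{lemma}
\label{lem-noise}
For every node $t$ there is a random $1$-Lipschitz function $\phi_t:X\to\R$, with
$|\phi_t|\leq h_t$, such that:
\begin{enumerate}
\item $\phi_t=\frac12\om h_t+\chi$, where $\om$ is uniformly distributed in $[0,1]$
and independent of the random function $\chi$.
\item If $\min(h_t(x),h_t(v))\leq 8d(x,v)$ and $\si=h_t(x)+h_t(v)>0$, then for every
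Borel set $W\subset\R$,
$$
\Prob\big(\phi_t(x)-\phi_t(v)\in W\big)\leq C\,(|W|/\si)^{1/2}\,.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\in\Z$, let $P_j$ be a random partition as above with $\Delta=2^j/10$, and let
$P_j(x)$ be the set containing $x$. Attach independent uniform variables
$\om_{j,U}\in[0,1]$ to the sets $U\in P_j$. Put
$\theta_j(r)=\dist(r,\R\setminus(2^{j-1},2^{j+2}))$, and
$$
\chi(x)=\frac1{12}\sum_j\om_{j,P_j(x)}
\min\big\{\dist(x,X\setminus P_j(x)),\;\theta_j(h_t(x))\big\}\,.
$$
Each term of the sum is $1$-Lipschitz, and at most three are nonzero at any point.
So $\chi$ is $\frac12$-Lipschitz, and it vanishes where $h_t$ does. Define $\phi_t$
by (1).

In (2) we may assume $h_t(x)\geq h_t(v)$, so that $h_t(x)\leq 9d(x,v)$. Choose $j$
with $2^j\leq h_t(x)<2^{j+1}$. Then $v\notin P_j(x)$, so $\om_{j,P_j(x)}$ does not
appear in $\phi_t(v)$. For $\de\leq\frac12$, its coefficient in $\phi_t(x)$ is at
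least $\de2^j/12$, outside an event of probability $O(\de)$. Hence the probability
in (2) is $O(\de+|W|/(\de\si))$. Now optimize over $\de$.
\end{proof}

\subsection{Geometric sequences}
If $\ka$ is the reciprocal of a positive integer, put
$$
\La_\ka=\{0\}\cup\{\pm2^{j\ka}\mid j\in\Z\}\,,\qquad \La=\La_1\subset\La_\ka\,.
$$
We will use two properties of these sets. First, since $2^\ka\leq1+\ka$, a
nondecreasing map $\psi:\R\to\R$ which fixes $c+\La_\ka$ pointwise satisfies
\begin{equation}
\label{eqn-displacement}
|\psi(y)-y|\leq\ka\,|y-c|\,.
\end{equation}
Second, $\La_\ka$ is {\bf thin}: for $0<\de<\frac12$, its intersection with any
interval of length $\si$ can be covered by $O(\ka^{-1}\log\frac1\de)$ intervals of
length $\de\si$. To see this, consider separately the points of absolute value at
most $\de\si$, between $\de\si$ and $\si$, and greater than $\si$.

\section{Stacks and levels}
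\label{sec-levels}

This section involves no randomness. We assign a level to each node, and show that
every path in the tree contains a node which is well placed for the lower bound.

\subsection{The stack of a node}
For $s\preceq t$, let
$$
S(s,t)=\{(a,v)\in B_t\times B_t\mid a\neq v,\;4h_s(a)\leq d(a,v)\}\,.
$$
If $s\preceq s'\preceq t$, then $S(s,t)\subset S(s',t)$.

\begin{definition}
The {\bf stack} of a node $t$ is a sequence $o=s_0\prec\cdots\prec s_\ell=t$, defined
recursively. The stack of $o$ is $(o)$. Suppose the stack of $t^-$ is
$(s_0,\ldots,s_j)$.
\begin{itemize}
\item If $t$ is not a copy, and $S(s_{\ell-1},t)=S(s_\ell,t)$ for some
$1\leq\ell\leq j$, take the least such $\ell$. The stack of $t$ is
$(s_0,\ldots,s_{\ell-1},t)$, and we say that $t$ {\bf replaces} $s_\ell$.
\item Otherwise the stack of $t$ is $(s_0,\ldots,s_j,t)$.
\end{itemize}
The {\bf level} $\ell(t)$ is the index of $t$ in its stack. For $t\neq o$, the
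{\bf predecessor} $p(t)$ is the entry just before $t$.
\end{definition}

Thus $s$ remains in the stack along a descending path until the path meets a node of
level at most $\ell(s)$. By definition,
\begin{equation}
\label{eqn-replace}
S(p(t),t)=S(s,t)\qquad\text{if $t$ replaces $s$.}
\end{equation}
If $t$ is not a copy, then the sets $S(s_i,t)$, $0\leq i<\ell(t)$, increase strictly,
so $\ell(t)\leq k(k-1)+1$. It follows that every node has level at most
$$
m=k^2+1\,.
$$

\subsection{Clean nodes}
Let $\eta\in(0,\frac18)$; its value will be fixed in Section \ref{sec-lower}. Suppose
$Z$ is a set of one or two vertices in a bag $B_{t_*}$. For $t\preceq t_*$ put
$R(t)=\max_{x\in Z}h_t(x)$. This is nonincreasing along $[o,t_*]$, and $R(t_*)=0$.

\begin{definition}
\label{def-clean}
A node $t\in(o,t_*]$ with $R=R(t)>0$ is {\bf clean} if there are $x\in Z$ and
$a\in B_t$ such that $h_t(x)=R$, $d(a,x)\leq 2R$, and every $v\in B_t$ satisfies
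$$
d(a,v)\leq\eta R\qquad\text{or}\qquad(a,v)\in S(p(t),t)\,.
$$
We let $t'$ denote the first node of $(t,t_*]$ with $R(t')\leq\eta R$.
\end{definition}

\begin{lemma}
\label{lem-descent}
Let $t_0\preceq t_*$ be a copy with $R(t_0)>0$, and put $M=2^m\lceil8\eta^{-2}\rceil$.
There is a clean node $t\in[t_0,t_*]$ such that $R(t)\geq\eta^mR(t_0)$, and at most
$M$ nodes of $(t,t']$ have level less than $\ell(t)$.
\end{lemma}
\begin{proof}
The node $t_0$ is clean, because its predecessor has the same bag. So it suffices to
show that if $t$ is clean, and more than $M$ nodes of $(t,t']$ have level less than
$\ell(t)$, then one of these nodes other than $t'$ is clean. Indeed, passing to such
a node lowers the level, and decreases $R$ by a factor of at most $\eta^{-1}$.

Let $R=R(t)$. The function $r\mapsto\sum_{x\in Z}h_r(x)$ is monotone on $(t,t')$,
with values in $[0,2R]$. Hence there is a subpath of $(t,t')$ on which it varies by
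at most $\eta^2R/4$, and which contains $2^m$ nodes of level less than $\ell(t)$.

A sequence of at least $2^j$ integers taking at most $j$ values has two equal terms
with only larger terms between them. (If the minimum occurs twice, take consecutive
occurrences. Otherwise apply induction to the longer side of the minimum.) So the
subpath contains nodes $q\prec r$ such that $r$ replaces $q$, and $\ell(r)<\ell(t)$.

Choose $x\in Z$ with $h_r(x)=R(r)>\eta R$. By (\ref{eqn-through}) there is an
$a\in B_r$ with $h_q(a)+d(a,x)=h_q(x)$. Since $h_q(x)\leq R(r)+\eta^2R/4$ and
$d(a,x)\geq R(r)$, we get
$$
d(a,x)\leq2R(r)\,,\qquad 4h_q(a)\leq\eta R(r)\,.
$$
If $v\in B_r$ and $d(a,v)>\eta R(r)$, then $(a,v)\in S(q,r)=S(p(r),r)$ by
(\ref{eqn-replace}). Thus $r$ is clean.
\end{proof}

\section{Families of Lipschitz functions}
\label{sec-families}

We now attach $N$ functions $u_{t,1},\ldots,u_{t,N}:X\to\R$ to each node $t$, where
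$$
n_\ell=(2\cdot k!)^{m-\ell}\quad(0\leq\ell\leq m)\,,\qquad N=n_0\,.
$$
The construction uses constants $\al_\ell,\ka_\ell,\ga_\ell,\be_\ell,\eps_\ell\in(0,1]$.
They are chosen in this order, first for $\ell=0$, then for $\ell=1$, and so on. We set
\begin{equation}
\label{eqn-constants}
\al_0=1\,,\quad \al_{\ell+1}=\frac{\eps_\ell}{2N}\,,\quad
L_\ell=\frac{26N}{\ga_\ell}\,,\quad
\eps_\ell=\min\Big(\al_\ell,\frac{\be_\ell}{L_\ell}\Big)\,.
\end{equation}
The remaining constants are fixed in Lemma \ref{lem-generic}, subject to
$\ka_\ell^{-1}\in\Z$, $\ga_\ell\leq\ka_\ell$ and $\be_\ell\leq\ka_\ell/8$. In
particular $\eps_\ell\leq\ga_\ell/2$.

\subsection{The construction}
Independently for each node $t$, toss a fair coin and sample a function $\phi_t$ from
Lemma \ref{lem-noise}. We call these data the {\bf environment}.

Certain nodes will be declared {\bf active}. An active node $t$ of level $\ell$
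carries a set $A_t\subset[N]$ of $n_\ell$ indices, a function $f_t:X\to\R$, and a
closed set $\Th_t\subset\R$. The root is active, with
$$
A_o=[N]\,,\qquad u_{o,i}=f_o=\phi_o\,,\qquad \Th_o=\La_{\ka_0}\,.
$$

Let $t\neq o$, $p=p(t)$ and $\ell=\ell(t)$. We declare $t$ active if $p$ is active,
the coin at $t$ shows heads, and
\begin{align}
\label{eqn-reg1}
\dist(f_p(a),\Th_p)&\geq\ga_{\ell-1}h_p(a)&&\text{for all }a\in B_t\,,\\
\label{eqn-reg2}
|f_p(a)-f_p(v)|&\geq\ga_{\ell-1}\big(h_p(a)+h_p(v)\big)&&\text{for all }(a,v)\in S(p,t)\,.
\end{align}
If $t$ is not active, put $u_{t,i}=u_{t^-,i}$ for all $i$.

Suppose $t$ is active. Since $|A_p|=2n_\ell\cdot k!$, there are a set $J_t\subset A_p$
of $2n_\ell$ indices and a linear ordering of $B_t$, such that $u_{t^-,i}$ is
nondecreasing on $B_t$ for every $i\in J_t$. Take the lexicographically first such
set, and let $A_t$ be its first half. Let $\bar u_t$ be the average of the $u_{t^-,i}$
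over $i\in J_t$, and define
$$
u_{t,i}=
\begin{cases}
\bar u_t+\al_\ell\phi_t&\text{if }i\in A_t\,,\\
\bar u_t-\al_\ell\phi_t&\text{if }i\in J_t\setminus A_t\,,\\
u_{t^-,i}&\text{if }i\notin J_t\,.
\end{cases}
$$
Finally, put
$$
f_t=\bar u_t+\al_\ell\phi_t\,,\qquad
\Th_t=\Th_p\cup\big(f_t(B_t)+\La_{\ka_\ell}\big)\,.
$$

Note that if $t$ is active, then every earlier entry $s$ of its stack is active, and
$J_t\subset A_s$, $\Th_s\subset\Th_{p(t)}$.

\subsection{The perturbations do not accumulate}

\begin{lemma}
\label{lem-invariant}
Let $s$ be an active node of level $\ell$ in the stack of $t$. Then the functions
$u_{t,i}-f_s$, $i\in A_s$, are $\eps_\ell$-Lipschitz, and
\begin{equation}
\label{eqn-invariant}
\sum_{i\in A_s}(u_{t,i}-f_s)=0\,,\qquad
|u_{t,i}-f_s|\leq\eps_\ell h_s\quad\text{for }i\in A_s\,.
\end{equation}
All the functions $u_{t,i}$ and $f_s$ are $2$-Lipschitz.
\end{lemma}
\begin{proof}
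Fix distinct $x,y\in X$, and write $Du=(u(x)-u(y))/d(x,y)$. We claim that
\begin{equation}
\label{eqn-permutohedron}
\big(D(u_{t,i}-f_s)\big)_{i\in A_s}\in\eps_\ell\,\Pi_{n_\ell}\,.
\end{equation}
We use induction on the length of $[s,t]$. The vector is zero if $s=t$. Otherwise let
$r$ be the entry after $s$ in the stack of $t$. By induction,
(\ref{eqn-permutohedron}) holds for the pair $(s,r^-)$. Every node of $[r,t]$ has $r$
in its stack. So if $r$ is not active, then $u_{t,i}=u_{r^-,i}$ for all $i$, and the
claim follows.

If $r$ is active, then $u_{t,i}=u_{r^-,i}$ for $i\notin J_r$. For $i\in J_r$ we have
$u_{t,i}=\bar u_r+w_i$, where
$$
w_i=
\begin{cases}
\al_{\ell+1}\phi_r+(u_{t,i}-f_r)&\text{if }i\in A_r\,,\\
-\al_{\ell+1}\phi_r&\text{if }i\in J_r\setminus A_r\,.
\end{cases}
$$
By the claim for the pair $(r,t)$, the numbers $Dw_i$ add up to zero, and
$|Dw_i|\leq\al_{\ell+1}+\eps_{\ell+1}\leq\eps_\ell/N$. Lemma \ref{lem-average} now
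gives (\ref{eqn-permutohedron}).

For $r\succeq s$, the function $\phi_r$ vanishes on $\{h_s=0\}$. Hence $u_{t,i}=f_s$
on this set for $i\in A_s$, and (\ref{eqn-invariant}) follows from
(\ref{eqn-permutohedron}). For the last assertion, take $s=o$, and note that each
$f_s$ is one of the $u_{s,i}$.
\end{proof}

\subsection{General position}
The coins and the functions $\phi_r$, $r\prec s$, determine whether $s$ is active. If
it is, they also determine $f_s-\al_{\ell(s)}\phi_s$ and the values of $f_s$ on $B_s$,
and hence the set $\Th_s$. In the next lemma we condition on these data.

\begin{lemma}
\label{lem-generic}
Let $\tau=1/(8mk^2)$. The constants $\ka_\ell,\ga_\ell,\be_\ell$ can be chosen,
depending only on $k$, so that the following holds. Let $s$ be active of level $\ell$,
and write $f=f_s$, $h=h_s$, $n=n_\ell$. For any fixed $x,v,a\in X$, $z\in B_s$ and
$R>0$, each of the statements below has conditional probability at least $1-\tau$.
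\begin{enumerate}
\item If $\min(h(x),h(v))\leq8d(x,v)$, then
$$
\dist(f(x)-f(v),\La)\geq5\ka_\ell\big(h(x)+h(v)\big)\,.
$$
\item $\dist(f(x),\Th_s)\geq\ga_\ell h(x)$.
\item Let $\Sigma$ be the set of sums of $n$ elements, with repetition allowed, of
$$
\{\la\in\La\mid|\la|\leq9NR\}\cup\{\theta\in\Th_s\mid|\theta-f(z)|\leq6L_\ell R\}\,.
$$
If $h(x)-h(a)\geq R/8$, then
$$
\dist\big(nf(x)-jf(a),\Sigma\big)>4N\be_\ell R\qquad\text{for }j=0,\ldots,n\,.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
In each part, implied constants may depend on the constants already chosen.

(1). We may assume $\si=h(x)+h(v)>0$. The variable $f(x)-f(v)$ takes values in a fixed
interval of length $2\si$. Since $\La$ is thin, its $5\ka_\ell\si$-neighborhood meets
this interval in a set of measure $O(\si\ka_\ell\log\frac1{\ka_\ell})$. By Lemma
\ref{lem-noise}(2), the probability of failure tends to zero with $\ka_\ell$.

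(2). We may assume $h(x)>0$. Given $\chi$, the variable $f(x)$ is uniform on an
interval of length $\al_\ell h(x)/2$. The set $\Th_s$ is a union of at most $(m+1)k$
translates of the thin sets $\La_{\ka_0},\ldots,\La_{\ka_\ell}$. So the probability of
failure is $O(\ga_\ell\log\frac1{\ga_\ell})$.

(3). By thinness, $\Sigma$ is covered by $O((\log\frac1{\be_\ell})^N)$ intervals of
length $N\be_\ell R$. Given $\chi$, the variable $nf(x)-jf(a)$ is uniform on an
interval of length
$$
\tfrac12\al_\ell\big(nh(x)-jh(a)\big)\geq\al_\ell R/16\,.
$$
So the probability of failure is $O(\be_\ell(\log\frac1{\be_\ell})^N)$.
\end{proof}

\section{The diffusion}
\label{sec-diffusion}

In this section and the next, the environment is fixed. We introduce further random
choices, and write $\E'$ for the expectation over these choices alone.

\subsection{Two kinds of monotone maps}
Let $t\neq o$ be active, with predecessor $p$, and put $\ga=\ga_{\ell(p)}$. A vertex
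$a\in B_t$ is {\bf isolated at $t$} if $(a,v)\in S(p,t)$ for all
$v\in B_t\setminus\{a\}$. Let $b_a=\ga h_p(a)/4$ if $a$ is isolated at $t$, and
$b_a=0$ otherwise.

\begin{lemma}
\label{lem-maps}
There are nondecreasing $N$-Lipschitz maps $g_{t,i}:\R\to\R$, $i\in J_t$, such that:
\begin{enumerate}
\item The average of the $g_{t,i}$ over $i\in J_t$ is the identity.
\item $g_{t,i}$ fixes $\Th_p$ pointwise.
\item $g_{t,i}(\bar u_t(a)+\la)=u_{t^-,i}(a)+\la$ whenever $a\in B_t$ and
$|\la|\leq b_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the vectors in $\R^{J_t}$ which are either constant with value
$\theta\in\Th_p$, or of the form $(u_{t^-,i}(a)+\la)_{i\in J_t}$ with $a\in B_t$ and
$|\la|\leq b_a$. We claim that any two of them are comparable coordinatewise.

By (\ref{eqn-invariant}), each coordinate of a vector associated with $a$ is within
$\ga h_p(a)/2$ of $f_p(a)$. In particular the vector is constant if $h_p(a)=0$. By
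(\ref{eqn-reg1}), it is comparable with every $\theta\in\Th_p$. Two vectors associated
with the same vertex differ by a constant. Two vectors associated with distinct
vertices are comparable by (\ref{eqn-reg2}) if one of the vertices is isolated, and by
the choice of $J_t$ if neither is. This proves the claim.

It follows that each of these vectors is determined by the average of its coordinates,
and that its $i$-th coordinate is a nondecreasing function $g_{t,i}$ of that average.
The set of averages is closed, and unbounded in both directions. Extend $g_{t,i}$
affinely across the complementary intervals. Then (1)--(3) hold, and the Lipschitz
bound follows from (1) and monotonicity.
\end{proof}

For $i\notin J_t$ we let $g_{t,i}$ be the identity.

The second kind of map is the direct counterpart of the diffusion step in \cite{ck}.
For $i\in[N]$ and $\si\in\{-1,1\}$, put
$$
\Xi_{t,i}=\Th_p\cup\big(u_{t^-,i}(B_t)+\La\big)\,,\qquad
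c_{t,i}^\si(y)=y+\si\dist(y,\Xi_{t,i})\,.
$$
The two maps $c_{t,i}^{\pm1}$ are nondecreasing and $2$-Lipschitz. They fix
$\Xi_{t,i}$ pointwise, and their average is the identity.

\subsection{The random function}
We choose an index $i_t\in[N]$ at each node, and a map $\psi_t$ at each node other
than the root. The index $i_o$ is uniform in $[N]$. If $t$ is not active, then
$i_t=i_{t^-}$ and $\psi_t$ is the identity.

Suppose $t\neq o$ is active, and let $i=i_{t^-}$. We choose $i_t$ uniformly in $J_t$
if $i\in J_t$, and set $i_t=i$ otherwise. We also choose a uniform sign $\si_t$, and
put
$$
\psi_t=c_{t,i}^{\si_t}\circ g_{t,i}\,.
$$
All these choices are made independently. Each $i_t$ is uniform in $[N]$.

Write $U_t=u_{t,i_t}$. Since $\phi_t$ vanishes on $B_t$, Lemma \ref{lem-maps}(3) gives
\begin{equation}
\label{eqn-compatible}
\psi_t(U_t(a))=U_{t^-}(a)\qquad\text{for }a\in B_t\,.
\end{equation}
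For $s\preceq t$, let $\Psi_s^t$ be the composition of the maps $\psi_r$, $r\in(s,t]$,
with $\psi_t$ applied first. Define $F_s:X_s\to\R$ by
$$
F_s(x)=\Psi_s^t(U_t(x))\,,\qquad\text{where }t\succeq s\text{ and }x\in B_t\,.
$$
By (\ref{eqn-compatible}) and the connectedness of $T_x$, this does not depend on $t$.
Put $F=F_o$. Then $F=\Psi_o^s\circ F_s$ on $X_s$. We will show that a constant
multiple of $F$ satisfies Theorem \ref{thm-line}.

\section{Estimates on stars}
\label{sec-stars}

The first lemma plays the role of the conservation law in \cite{ck}.

\begin{lemma}
\label{lem-mean}
\mbox{}
\begin{enumerate}
\item $\E'[\Psi_s^t(y)\mid i_t]=y$ for all $s\preceq t$ and $y\in\R$.
\item $\E'|F(x)-F(y)|=\E'|F_s(x)-F_s(y)|$ for all $x,y\in X_s$.
\item $\E'|F(x)-F(y)|\leq2d(x,y)$ for all $x,y\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). We use induction on the length of $[s,t]$, and may assume that $t\neq s$ is
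active. Given $i_{t^-}$, the map $\Psi_s^{t^-}$ is independent of $(i_t,\si_t)$, and
its mean is the identity. So we may replace $\Psi_s^t$ by $\psi_t$. Averaging over
$\si_t$ replaces $\psi_t$ by $g_{t,i_{t^-}}$. This is the identity if $i_t\notin J_t$.
Given any value of $i_t$ in $J_t$, the index $i_{t^-}$ is uniform in $J_t$, and Lemma
\ref{lem-maps}(1) applies.

(2). Given $i_s$, the nondecreasing map $\Psi_o^s$ is independent of $F_s$, and its
mean is the identity.

(3). If $x,y\in B_s$, then (2) gives $\E'|F(x)-F(y)|=\E'|U_s(x)-U_s(y)|\leq2d(x,y)$.
In general, add these inequalities along a shortest path.
\end{proof}

To pass from pairs to stars, we need a bound which holds surely, and hence on all
branches of $T_w$ at once.

\begin{lemma}[Bounded stretching at a vertex]
\label{lem-stretch}
There is a constant $C$ such that if $s$ is the top of $w$ and $t\in T_w$, then
$$
|\Psi_s^t(y)-U_s(w)|\leq C\,|y-U_t(w)|\qquad\text{for all }y\in\R\,.
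$$
\end{lemma}
\begin{proof}
Call a node of $(s,t]$ exceptional if it replaces a proper ancestor of $s$. Each
exceptional node removes a proper ancestor of $s$ from the stack, so there are at most
$m$ of them. Each $\psi_r$, $r\in(s,t]$, is $2N$-Lipschitz and sends $U_r(w)$ to
$U_{r^-}(w)$. It therefore suffices to prove
\begin{equation}
\label{eqn-run}
|\Psi_{q}^{q'}(y)-U_q(w)|\leq C'\,|y-U_{q'}(w)|
\end{equation}
for every subpath $(q,q']\subset(s,t]$ without exceptional nodes.

The stacks of the nodes of $[q,q']$ all contain the same proper ancestors of $s$. Let
$p$ be the last of these, if there is one. For $r\in(q,q']$ and $\la\in\La$, we say
that $\psi_r$ respects $\la$ if
$$
\psi_r(U_r(w)+\la)=U_{r^-}(w)+\la\,.
$$
Since $w\in B_r$, the map $c^{\si_r}_{r,i_{r^-}}$ at an active node $r$ fixes
$U_{r^-}(w)+\La$. So $\psi_r$ respects every $\la$, except possibly when $r$ is active
and $i_{r^-}\in J_r$. In that situation there are two cases.

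{\em Case 1. $p(r)\in T_w$.} By (\ref{eqn-invariant}) we have
$U_r(w)=U_{r^-}(w)=f_{p(r)}(w)$. The map $\psi_r$ fixes $\Th_{p(r)}$, which contains
$f_{p(r)}(w)+\La$. So $\psi_r$ respects every $\la$.

{\em Case 2. $p(r)=p$.} Since $r^-\in T_w$, we have $p(r)\neq r^-$, so $r$ replaces
some node $r_0$. As $r$ is not exceptional, $r_0\in T_w$, and so $h_{r_0}(w)=0$. By
(\ref{eqn-replace}), $w$ is isolated at $r$. Thus $\psi_r$ respects every $\la$ with
$|\la|\leq\ga h_p(w)/4$, where $\ga=\ga_{\ell(p)}$.

Let $e=|y-U_{q'}(w)|$, and choose $\la\in\La$ with $e\leq\la\leq2e$. If Case 2 never
occurs, or if $e\leq\ga h_p(w)/8$, then all the maps respect $\pm\la$. Monotonicity
then gives (\ref{eqn-run}) with $C'=2$.

Now suppose that Case 2 occurs, and $e>\ga h_p(w)/8$. Then $p$ is active, and
$i_r\in A_p$ for some $r\in[q,q']$. Since $J_r\subset A_p$ for all active
$r\in(q,q']$, we have $i_r\in A_p$ for every $r\in[q,q']$. Let $z\in B_p$ be nearest
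to $w$. By Lemma \ref{lem-invariant}, both $U_q(w)$ and $U_{q'}(w)$ are within
$2h_p(w)$ of $f_p(z)$. The map $\Psi_q^{q'}$ fixes $\Th_p\supset f_p(z)+\La$. By
(\ref{eqn-displacement}),
\begin{align*}
|\Psi_q^{q'}(y)-U_q(w)|&\leq2|y-f_p(z)|+2h_p(w)\\
&\leq2e+6h_p(w)\leq(2+48/\ga)\,e\,.\qedhere
\end{align*}
\end{proof}

\begin{corollary}
\label{cor-star}
$\E'\diam F(\Star(w,r))\leq4Cr$ for all $w\in X$ and $r>0$.
\end{corollary}
\begin{proof}
Let $s$ be the top of $w$. Every $x\in\Star(w,r)$ lies in $B_t$ for some $t\in T_w$,
and $|U_t(x)-U_t(w)|\leq2r$. So Lemma \ref{lem-stretch} gives
$|F_s(x)-U_s(w)|\leq2Cr$. Therefore
$$
\diam F(\Star(w,r))\leq\Psi_o^s(U_s(w)+2Cr)-\Psi_o^s(U_s(w)-2Cr)\,.
$$
The right hand side has mean $4Cr$, by Lemma \ref{lem-mean}(1).
\end{proof}

\section{Proof of Theorem \ref{thm-line}}
\label{sec-lower}

It remains to bound $\E|F(x)-F(y)|$ from below, where $\E$ includes the average over
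the environment. Points in a common bag will be separated by the perturbations
$\phi_s$, and points on different branches by the signs $\si_t$. We fix
$$
\eta=\frac{\min_\ell\be_\ell}{100N}\,.
$$

\subsection{Favorable environments}
Suppose $t$ is a clean node provided by Lemma \ref{lem-descent}, and let $s=p(t)$.
Call the environment {\bf favorable} if $t$ is active, and the coin shows tails at
every node of $(t,t']$ of level less than $\ell(t)$.

\begin{lemma}
\label{lem-favorable}
\mbox{}
\begin{enumerate}
\item Prescribe at most $k+2$ instances of the statements in Lemma \ref{lem-generic}
at the node $s$. With probability at least $2^{-m-M-1}$, the environment is favorable
and all of these instances hold.
\item In a favorable environment, (\ref{eqn-invariant}) holds for the pairs $(s,t^-)$
and $(s,t')$, the map $\Psi_{t^-}^{t'}$ fixes $\Th_s$ pointwise, and $i_{t^-}\in A_s$
if and only if $i_{t'}\in A_s$.
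\end{enumerate}
\end{lemma}
\begin{proof}
(1). Let $s_0,\ldots,s_j=t$ be the stack of $t$. With probability at least $2^{-m-M}$,
the coins at $s_1,\ldots,s_j$ show heads, and the required coins in $(t,t']$ show
tails. Condition on any such outcome of all the coins.

Suppose $s_i$ is active, where $i<j$. Then $s_{i+1}$ is active provided that it
satisfies the at most $k^2$ inequalities (\ref{eqn-reg1}), (\ref{eqn-reg2}). Each of
these follows from an instance of Lemma \ref{lem-generic}(1) or (2) at $s_i$. So the
total conditional probability of failure is at most $(mk^2+k+2)\tau\leq\frac12$.

(2). Let $r\in[t,t']$ be active. Then $\ell(r)>\ell(s)$. The entry of level $\ell(s)$
in the stack of $r$ is active, and it either equals $s$ or lies in $(t,t']$. The
latter is excluded by the coins, so this entry is $s$. Hence $J_r\subset A_s$, and
$\psi_r$ fixes $\Th_s$.

The functions at $t'$ agree with those at the last active node of $[t,t']$. Both this
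node and $t^-$ have $s$ in their stacks, so Lemma \ref{lem-invariant} applies to them.
\end{proof}

In the next two proofs we write $f=f_s$, $h=h_s$, $A=A_s$, and omit the subscript
$\ell(s)$ from the constants.

\subsection{Points in a common bag}

\begin{lemma}
\label{lem-samebag}
There is a constant $c_1>0$ such that $\E|F(x)-F(y)|\geq c_1d(x,y)$ whenever $x$ and
$y$ lie in a common bag.
\end{lemma}
\begin{proof}
Let $Z=\{x,y\}\subset B_{t_*}$, and assume $D=d(x,y)>0$. Since $B_o$ is a single
vertex, $R(o)\geq D/2$. Let $t_0$ be the last node of $[o,t_*]$ with $R(t_0)\geq D/4$.
The next bag on the path must contain a new vertex, so $t_0$ is a copy. This one new
vertex cannot be at distance less than $D/4$ from both $x$ and $y$. So one of $x,y$ is
within $D/4$ of $B_{t_0}$, and $R(t_0)\leq5D/4$.

Apply Lemma \ref{lem-descent} to obtain $t$, with $R=R(t)\geq\eta^mD/4$. By symmetry
we may assume that $x$ and some $a\in B_t$ are as in Definition \ref{def-clean}. We
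claim that
$$
R\leq h(x)\leq5D/4\,.
$$
The first inequality holds because $h\geq h_t$. If $t=t_0$, then $h(x)=R(t_0)$, which
gives the second. Otherwise $R<D/4$. Choosing $v\in B_t$ nearest to $y$, we get
$D/4<d(a,v)<7D/4$. Since $t$ is clean, $(a,v)\in S(s,t)$, and so
$h(x)\leq d(a,v)/4+2R\leq D$.

Consider a favorable environment in which Lemma \ref{lem-generic}(1) holds for the
pair $x,y$. Then $|f(x)-f(y)|\geq5\ka R$. Choose $x',y'\in B_{t'}$ within $\eta R$ of
$x,y$ respectively. By Lemmas \ref{lem-mean}(2) and \ref{lem-favorable}(2),
\begin{align*}
\E'|F(x')-F(y')|&=\frac1N\sum_{i=1}^N|u_{t',i}(x')-u_{t',i}(y')|\\
&\geq\frac{|A|}N\,|f(x')-f(y')|\geq\frac{(5\ka-4\eta)R}{N}\,.
\end{align*}
By Lemma \ref{lem-mean}(3), replacing $x',y'$ with $x,y$ costs at most $4\eta R$. Thus
$\E'|F(x)-F(y)|\geq\ka R/N$. Lemma \ref{lem-favorable}(1) completes the proof.
\end{proof}

\subsection{Points on different branches}

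\begin{lemma}
\label{lem-branches}
There is a constant $c_2>0$ such that if $t_0$ is a copy, $x\in X_{t_0}$, and $y$ lies
in the bag of some node outside the subtree rooted at $t_0$, then
$$
\E|F(x)-F(y)|\geq c_2\,h_{t_0}(x)\,.
$$
\end{lemma}
\begin{proof}
We may assume $h_{t_0}(x)>0$. Apply Lemma \ref{lem-descent} with $Z=\{x\}$ and with
$t_*$ the top of $x$. We obtain $t$ and $a\in B_t$ as in Definition \ref{def-clean},
with $R=h_t(x)\geq\eta^mh_{t_0}(x)$. Choose $x'\in B_{t'}$ with $d(x,x')\leq\eta R$.
Put $H=h(x')$, and choose $z\in B_s$ with $d(z,x')=H$.

\medskip
{\em Step 1. The position of $x'$.}
Call $v\in B_t$ near if $d(a,v)\leq\eta R$, and far otherwise. If $v$ is near, then
$h(v)+d(v,x)\geq h(a)+(1-\eta)R$. If $v$ is far, then since $d(v,x)\geq R$,
$$
4h(a)\leq d(a,v)\leq2R+d(v,x)\leq3d(v,x)\,.
$$
So in this case $d(v,x)\geq h(a)+R/4$. By (\ref{eqn-through}) we get
$h(x)\geq h(a)+R/4$, and hence
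\begin{equation}
\label{eqn-radial}
H-h(a)\geq R/8\,.
\end{equation}
For far $v$ we also have
\begin{equation}
\label{eqn-far}
H\leq h(a)+3R\leq4d(v,x)\leq8d(v,x')\,.
\end{equation}

Now fix a favorable environment in which the following instances of Lemma
\ref{lem-generic} hold: (1) for $x'$ and each far $v$, (2) for $x'$, and (3) for
$x',a,z,R$. Their hypotheses are satisfied, by (\ref{eqn-radial}) and
(\ref{eqn-far}). We will show that
\begin{equation}
\label{eqn-goal}
\E'|F(x')-F(y)|\geq\frac{\be R}{6N}\,.
\end{equation}
Since $\E'|F(x)-F(x')|\leq2\eta R$, this and Lemma \ref{lem-favorable}(1) imply the
lemma.

\medskip
{\em Step 2. Resampling the branch.}
Let $Y=F_{t^-}(x')$. Let $\tilde Y$ be obtained in the same way, after independently
repeating the choices of indices and signs in the subtree rooted at $t$. This affects
neither $F(y)$ nor $\Psi_o^{t^-}$. The triangle inequality and Lemma
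\ref{lem-mean}(1) give
\begin{equation}
\label{eqn-resample}
2\,\E'|F(x')-F(y)|\geq\E'\big|\Psi_o^{t^-}(Y)-\Psi_o^{t^-}(\tilde Y)\big|
=\frac1N\sum_{i=1}^NV_i\,,
\end{equation}
where $V_i=\E'[\,|Y-\tilde Y|\mid i_{t^-}=i\,]$. Put $y_i=\E'[Y\mid i_{t^-}=i]$ and
$\Xi_i=\Xi_{t,i}$.

Given $i_{t^-}=i$, we have $Y=W+\si_t\dist(W,\Xi_i)$, where the sign $\si_t$ is
independent of the pair $(W,\tilde Y)$. Averaging over $\si_t$, we see that the
conditional mean of $\dist(W,\Xi_i)$ is at most $V_i$. Hence the conditional mean of
$\dist(Y,\Xi_i)$ is at most $2V_i$. The conditional mean of $|Y-y_i|$ is at most
$V_i$, by Jensen's inequality. Therefore
$$
\dist(y_i,\Xi_i)\leq3V_i\,.
$$
In view of (\ref{eqn-resample}), it is enough to find an $i\in A$ with
$\dist(y_i,\Xi_i)>\be R$.

\medskip
{\em Step 3. The conditional means.}
Write $u_i=u_{t^-,i}$. We claim that
\begin{equation}
\label{eqn-sum}
\sum_{i\in A}y_i=nf(x')\,,
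\end{equation}
and that for every $i\in A$,
\begin{equation}
\label{eqn-close}
|y_i-u_i(a)|\leq6NR\,,\qquad|y_i-f(x')|\leq3\ka H\,.
\end{equation}

Recall that $Y=\Psi_{t^-}^{t'}(U_{t'}(x'))$. By Lemma \ref{lem-favorable}(2),
conditioning on $i_{t^-}\in A$ is the same as conditioning on $i_{t'}\in A$. So
(\ref{eqn-sum}) follows from Lemma \ref{lem-mean}(1) and (\ref{eqn-invariant}).

Next, $F_{t^-}(a)=U_{t^-}(a)$ by (\ref{eqn-compatible}), and $d(x',a)\leq3R$. So Lemma
\ref{lem-mean} gives $\E'|Y-U_{t^-}(a)|\leq6R$. Each index has probability $1/N$,
which proves the first inequality in (\ref{eqn-close}).

Finally, suppose $i_{t'}\in A$. Then $U_{t'}(x')$ is within $\eps H$ of $f(x')$, and
within $2H$ of $U_{t'}(z)=f(z)$. Since $\Psi_{t^-}^{t'}$ fixes $f(z)+\La_\ka$, it
moves $U_{t'}(x')$ by at most $2\ka H$, by (\ref{eqn-displacement}). This proves the
second inequality.

\medskip
{\em Step 4. Using general position.}
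Suppose that $\dist(y_i,\Xi_i)\leq\be R$ for every $i\in A$. If $v$ is far, then Lemma
\ref{lem-generic}(1), (\ref{eqn-close}) and (\ref{eqn-invariant}) give
\begin{align*}
\dist(y_i,u_i(v)+\La)&\geq5\ka(H+h(v))-3\ka H-\eps h(v)\\
&\geq2\ka H\geq\ka R/4>\be R\,.
\end{align*}
So each $y_i$ is within $\be R$ of $\Th_s$, or of $u_i(v)+\La$ for some near $v$. Let
$I\subset A$ be the set of indices for which the second alternative holds.

For $i\in I$, there is a $\la_i\in\La$ with
$$
|y_i-u_i(a)-\la_i|\leq(\be+2\eta)R\leq3\be R\,,
$$
and $|\la_i|\leq9NR$ by (\ref{eqn-close}).

For $i\in A\setminus I$, there is a $\theta_i\in\Th_s$ with $|y_i-\theta_i|\leq\be R$.
If such an index exists, then by Lemma \ref{lem-generic}(2),
\begin{align*}
\ga H&\leq|\theta_i-y_i|+|y_i-u_i(a)|+|u_i(a)-f(a)|+|f(a)-f(x')|\\
&\leq\be R+6NR+\eps H+6R\leq13NR+\ga H/2\,.
\end{align*}
Thus $H\leq LR$, and by (\ref{eqn-close}) we get
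$|\theta_i-f(z)|\leq\be R+5H\leq6LR$.

Whether or not $I=A$, we have
$$
\Big|\sum_{i\in I}u_i(a)-|I|\,f(a)\Big|\leq N\be R\,.
$$
Indeed, if $I=A$ then the left hand side vanishes by (\ref{eqn-invariant}). If
$I\neq A$, it is at most $N\eps h(a)\leq N\eps LR$, and $\eps L\leq\be$ by
(\ref{eqn-constants}). Inserting these estimates in (\ref{eqn-sum}) yields
$$
\Big|\,nf(x')-|I|\,f(a)-\sum_{i\in I}\la_i-\sum_{i\in A\setminus I}\theta_i\Big|
\leq4N\be R\,.
$$
This contradicts Lemma \ref{lem-generic}(3), and so (\ref{eqn-goal}) holds.
\end{proof}

\subsection{The general case}
Let $x,y\in X$. Let $q$ be the lowest common ancestor of their tops, so that
$x,y\in X_q$. The node $q$ is not a copy, since it either is a top or has two
children. By symmetry we may assume that $R=h_q(x)\geq h_q(y)$.

If $R>0$, then the child of $q$ in the direction of the top of $x$ is a copy, and its
subtree does not contain the top of $y$. So Lemma \ref{lem-branches} gives
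$$
\E|F(x)-F(y)|\geq c_2R\,,
$$
and this is trivial if $R=0$. Applying Lemma \ref{lem-samebag} to vertices of $B_q$
nearest to $x$ and $y$, and using Lemma \ref{lem-mean}(3), we also get
$$
\E|F(x)-F(y)|\geq c_1(d(x,y)-2R)-4R\,.
$$
Together these give $\E|F(x)-F(y)|\geq c\,d(x,y)$, where $c=c_1c_2/(c_2+2c_1+4)$. By
Corollary \ref{cor-star}, the random function $F/c$ satisfies Theorem \ref{thm-line}
with $K=4C/c$. \qed

\section{Proof of Theorems \ref{thm-vertex} and \ref{thm-main}}
\label{sec-flows}

\subsection{Duality}
Suppose we are given functions $l_v:E(v)\to[0,\infty)$, $v\in X$. Give each edge
$e=vw$ the length $l_v(e)+l_w(e)$, and let $d_l$ be the resulting path pseudometric.
Put
$$
Q_v(r)=\rho_v\big(\{e\in E(v)\mid l_v(e)\geq r\}\big)\,.
$$
This is nonincreasing in $r$, and $\int_0^\infty Q_v(r)\,dr$ is the value at $l_v$ of
the Lov\'asz extension of $\rho_v$. Linear programming duality for polymatroid
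networks \cite{ckrv} states that $\dem/C$ has a feasible routing if and only if
\begin{equation}
\label{eqn-dual}
\sum_{\{x,y\}}\dem(x,y)\,d_l(x,y)\leq C\sum_v\int_0^\infty Q_v(r)\,dr
\end{equation}
for every choice of the $l_v$.

\subsection{Polymatroid capacities}
Assume the cut condition. We prove (\ref{eqn-dual}) with $C=2K$. By continuity we may
assume that the $l_v$ are positive. Let $F$ be the random function given by Theorem
\ref{thm-line} for $d_l$. For $y\in\R$, let $S_y$ be the set of edges with exactly one
endpoint in $\{F\leq y\}$. Let $\mu$ be the product of the law of $F$ with Lebesgue
measure in $y$. Theorem \ref{thm-line}(1) and the cut condition give
\begin{equation}
\label{eqn-sweep}
\sum_{\{x,x'\}}\dem(x,x')\,d_l(x,x')\leq\int\dem(S_y)\,d\mu\leq\int\capa(S_y)\,d\mu\,.
\end{equation}

Assign each edge $e=vw$ to an endpoint $v$ with $l_v(e)\geq l_w(e)$. Let $r_v$ be the
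minimum of $l_v(e)$ over the edges $e\in S_y$ assigned to $v$. If there are none, put
$r_v=\infty$, with $Q_v(\infty)=0$. Since $\rho_v$ is monotone,
$$
\capa(S_y)\leq\sum_vQ_v(r_v)\,.
$$
If $r_v\leq r$, then $S_y$ contains an edge at $v$ of length at most $2r$, so $y$ lies
in the convex hull of $F(\Star(v,2r))$. By Theorem \ref{thm-line}(2), we have
$\mu(\{r_v\leq r\})\leq2Kr$ for all $r>0$. As $Q_v$ is nonincreasing, it follows that
$$
\int Q_v(r_v)\,d\mu\leq2K\int_0^\infty Q_v(r)\,dr\,.
$$
Combined with (\ref{eqn-sweep}), this gives (\ref{eqn-dual}). Theorem \ref{thm-main}
follows, with $C_k=2K(k)$. \qed

\subsection{Vertex capacities}
In the setting of Theorem \ref{thm-vertex}, put $\rho_v(S)=c(v)$ for every nonempty
$S\subset E(v)$. If $\pi$ sends each edge of a set $S\subset E$ to one of its
endpoints, then
$$
\sum_v\rho_v(\pi^{-1}(v))=\sum_{v\in\pi(S)}c(v)\,.
$$
A pair which is disconnected by deleting $S$ cannot be joined in $G\setminus\pi(S)$.
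So the cut condition holds for this polymatroid network, and Theorem \ref{thm-main}
provides a feasible routing of $\dem/C_k$. Every path containing $v$ uses an edge of
$E(v)$, so these paths have total weight at most $\rho_v(E(v))\leq c(v)$. \qed

\end{document}
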